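\documentclass[10pt]{article}
\usepackage[text={6in,650pt},centering]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{mathptmx}
\usepackage{hyperref}

\newcommand{\bfB}{\mathbf{B}}
\newcommand{\bfE}{\mathbf{E}}
\newcommand{\bfG}{\mathbf{G}}
\newcommand{\bfM}{\mathbf{M}}
\newcommand{\bfS}{\mathbf{S}}
\newcommand{\bfW}{\mathbf{W}}
\newcommand{\oW}{\overline{\mathbf{W}}}
\newcommand{\bbK}{\mathbb{K}}
\newcommand{\bbM}{\mathbb{M}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\rmB}{\mathrm{B}}
\newcommand{\rmD}{\mathrm{D}}
\newcommand{\rmE}{\mathrm{E}}
\newcommand{\rmF}{\mathrm{F}}
\newcommand{\rmH}{\mathrm{H}}
\newcommand{\rmP}{\mathrm{P}}
\newcommand{\rmT}{\mathrm{T}}
\newcommand{\rmV}{\mathrm{V}}
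\newcommand{\bV}{\mathrm{bV}}
\newcommand{\RV}{\mathrm{RV}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator*{\hocolim}{hocolim}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Th}{Theorem}
\renewcommand{\theTh}{\Alph{Th}}
\newtheorem{Co}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{The homology of the braided Higman--Thompson groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that the braided Thompson group $\bV$ is acyclic, and that the
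braided Higman--Thompson group $\bV_{n,r}$ has the homology of a component of
the double loop space of the Moore space $S^2\cup_{n-1}e^3$. This result and
the theorem of Szymik and Wahl on $\rmV_{n,r}$ are instances of one theorem,
valid for all purely infinite braided or symmetric operads. The method also
removes minimality from the purely infinite case of Li's theorem on topological
full groups. Comparison, on the other hand, cannot be removed from that
theorem: we construct a minimal, essentially principal Cantor groupoid whose
index map is not surjective. This disproves Matui's AH conjecture.
\end{abstract}

\section*{Introduction}

An element of the Higman--Thompson group $\rmV_{n,r}$ is described by two
$n$--ary forests with $r$ roots and a bijection between their leaves. Szymik and
Wahl~\cite{SW} showed that there is a map
\begin{equation}\label{eq:SW}\tag{$\star$}
\rmB\rmV_{n,r}\longrightarrow\Omega^\infty_0\bbM_{n-1},
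\end{equation}
with $\bbM_{n-1}$ the mod $n-1$ Moore spectrum, which is \emph{acyclic}: it is
a homology isomorphism for all local coefficient systems on the target. In
particular, Thompson's group $\rmV=\rmV_{2,1}$ is acyclic. Their theorem has been
extended to topological full groups by Li~\cite{Li}, and to scissors
automorphism groups by Kupers, Lemann, Malkiewich, Miller and
Sroka~\cite{KLMMS}. Palmer and Wu~\cite{PW2} applied Li's theorem to labelled
Thompson groups, and Delarue~\cite{Delarue} recomputed the stable homology
of the $\rmV_{n,r}$ by scanning.

In all of these results the pieces of an object are permuted. Braiding them
instead gives the group $\bV=\bV_{2,1}$ of Brin~\cite{Brin} and
Dehornoy~\cite{Dehornoy}, the braided Higman--Thompson groups
$\bV_{n,r}$~\cite{AC,SkW1}, and their ribbon and oriented ribbon versions
$\RV_{n,r}$ and $\RV^+_{n,r}$~\cite{Thumann,SkW1}. Skipper and Wu~\cite{SkW2}
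proved homological stability for the ribbon groups. They left open the value of
the homology, stability for $\bV_{n,r}$, and the question whether $\bV$ is
acyclic. The nearest computation is the acyclicity of the mapping class group of
a disc minus a Cantor set~\cite{PW1}. Our main result determines the homology of
all the groups $\bV_{n,r}$, in terms of the Moore spaces
$\rmP^3(m)=S^2\cup_m e^3$.

\begin{Th}\label{thm:main}
For all $n\ge2$ and $r\ge1$ there is an acyclic map
\[
\rmB\bV_{n,r}\longrightarrow\Omega^2_0\,\rmP^3(n-1).
\]
\end{Th}

Theorem~\ref{thm:labelled} does the same for the ribbon groups and for groups
with labels. It has the following consequences.

\begin{Co}[{\bf Theorem~\ref{thm:acyclic}}]
The groups $\bV$, $\RV_{2,1}$ and $\RV^+_{2,1}$ are acyclic.
\end{Co}

\begin{Co}[{\bf Theorem~\ref{thm:finite}}]
For $n\ge3$ and $d>0$, the group $\rmH_d(\bV_{n,r})$ is finite. The
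abelianization of $\bV_{n,r}$ is cyclic, of order $n-1$ for $n$ even and of
order $2(n-1)$ for $n$ odd.
\end{Co}

Forests play no role in the first half of the proof, which applies to Thumann's
operad groups~\cite{Thumann}. An operad has a category $\bfW$ of words and
subdivisions, and the operad group $\Gamma(X)$ is the fundamental group of $\bfW$
at the word $X$. We call the operad \emph{purely infinite} if the components of
the non-empty words form a group. This is automatic if there is one colour and an
operation of arity at least two.

\begin{Th}\label{thm:operad}
Let $\bfW$ be the category of a purely infinite braided or symmetric operad with
a calculus of fractions. For every non-empty word $X$, the canonical map
$\rmB\Gamma(X)\to\Omega_0\rmB|\bfW|$ is acyclic.
\end{Th}

The symmetric case overlaps with~\cite{Li,KLMMS}, and it leads to a short proof
of~\eqref{eq:SW}. The method gives something new in the symmetric setting as
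well. Let $\calG$ be an ample groupoid with compact Hausdorff unit space, with
topological full group $\rmF(\calG)$ and K-theory spectrum $\bbK(\calG)$.
Li~\cite[Thm.~B]{Li} proved that $\rmF(\calG)$ has the homology of
$\Omega^\infty_0\bbK(\calG)$ provided that $\calG$ is minimal, has no isolated
units, and has comparison. (The last condition says that a clopen set can be moved
into any non-empty clopen set that is strictly larger for all invariant
probability measures.) For purely infinite groupoids we show that minimality is
not needed.

\begin{Th}\label{thm:ample}
Suppose that every clopen set of units that meets all orbits of $\calG$ is
properly infinite. Then $\rmB\rmF(\calG)\to\Omega^\infty_0\bbK(\calG)$ is acyclic.
\end{Th}

The statement one would most like to have is Li's theorem for all minimal
groupoids over the Cantor set. Its counterpart in degree one is Matui's AH
conjecture~\cite[Conj.~2.9]{Matui16}, which predicts an exact sequence
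\[
\rmH_0(\calG)\otimes\bbZ/2\longrightarrow\rmH_1(\rmF(\calG))
\stackrel{I}\longrightarrow\rmH_1(\calG)\longrightarrow0
\]
whenever $\calG$ is minimal and essentially principal, with a Cantor set of
units. The conjecture holds in the presence of comparison~\cite{Li}, and hence
for amenable groupoids~\cite{LMW} (see also~\cite{ET}). Minimal groupoids without
comparison were first found by Boldrini and Prasad~\cite{BP}. We show that both
general statements are false.

\begin{Th}\label{thm:AH}
There is a second countable, Hausdorff, minimal and essentially principal ample
groupoid $\calG$ over the Cantor set such that the cokernel of the index map $I$
surjects onto $\bbZ$. For this groupoid,
$\rmB\rmF(\calG)\to\Omega^\infty_0\bbK(\calG)$ is not surjective on $\rmH_1$.
\end{Th}

We do not know whether there is a principal example.

As in~\cite{SW}, the proof of Theorem~\ref{thm:main} consists of a stability
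theorem and the identification of a group completion. Stability is proved in a
different way, without the destabilization complexes of~\cite{RWW}. We show that
the space of ways to split an object into non-empty summands is contractible.
Splitting complexes are used for stability in~\cite{GKRW}, together with a rank
grading. Here there is no rank, and we use a form of Nakayama's lemma instead.
Contractibility forces the first non-zero relative homology group of a
stabilization map to be generated by stabilized classes, while any two
stabilizations in a row annihilate it. The group completion is then described by
a mapping torus. This idea comes from~\cite{SW}, and we carry it out with a
simplicial model based on Stein's complexes~\cite{Stein}. The groupoid of
Theorem~\ref{thm:AH} is built by the free refinement process of
Wehrung~\cite{Wehrung} and of Ara and Exel~\cite{AE}, with an additional integer
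that records the index.

Section~\ref{sec:operads} recalls operad groups, and Section~\ref{sec:spaces}
treats their splitting complexes. Stability and Theorem~\ref{thm:operad} are
proved in Section~\ref{sec:stability}, and Theorem~\ref{thm:main} in
Section~\ref{sec:classifying}. Section~\ref{sec:explicit} contains the
computations, and Section~\ref{sec:ample} the proofs of Theorems~\ref{thm:ample}
and~\ref{thm:AH}. The braided and the symmetric case are treated together. We fix
$k\in\{2,\infty\}$, and write $\Br_p$ for the braid group on $p$ strands if $k=2$
and for the symmetric group if $k=\infty$. In the latter case, ``braided'' means
``symmetric''.

\section{Operads and their groups}\label{sec:operads}

In this section, we fix our conventions, following~\cite{Thumann}, and describe
the main examples. Operads are coloured braided operads in sets, and they have no
operations of arity zero.

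\subsection{The category of an operad}

An operad $\calO$ has an associated strict braided monoidal category $\bfW$. Its
objects are the finite words in the colours, and $\oplus$ is concatenation. We
write $|X|$ for the length of a word. A morphism $X\to c_1\cdots c_m$ is
represented by a tuple $(\beta;\theta_1,\dots,\theta_m)$, where
$\beta\in\Br_{|X|}$ carries $X$ to a concatenation $X_1\cdots X_m$ and
$\theta_j\in\calO(X_j;c_j)$. These tuples are subject to the relations
\begin{equation}\label{eq:rel}
\big((\beta_1\oplus\dots\oplus\beta_m)\beta;\theta_1,\dots,\theta_m\big)
\sim(\beta;\theta_1\beta_1,\dots,\theta_m\beta_m),\qquad\beta_j\in\Br_{|X_j|}.
\end{equation}
To compose, one moves braids past operations by cabling. We call a morphism
$X\to Y$ a \emph{subdivision} of $Y$ of length $|X|$. Note that $|X|\ge|Y|$, and
that $\bfW$ is the disjoint union of the empty word and the full subcategory
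$\oW$ of non-empty words.

\begin{definition}
The operad has a \emph{calculus of fractions} if the following conditions hold in
$\bfW$.
\begin{itemize}
\item[(F1)] Any two morphisms with the same target can be completed to a
commutative square.
\item[(F2)] If $hf=hg$, then $fh'=gh'$ for some $h'$.
\end{itemize}
It is \emph{purely infinite} if the semigroup $\pi_0\oW$ is a group.
\end{definition}

We assume (F1) and (F2) from now on. Let $L\colon\bfW\to\bfG$ be the
localization at all morphisms. The morphisms of the braided monoidal groupoid
$\bfG$ are fractions $fs^{-1}$, and $Lf=Lg$ if and only if $fh=gh$ for some $h$.
The \emph{operad groups} are the groups $\Gamma(X)=\Aut_\bfG(X)$.

\begin{lemma}\label{lem:fractions}
The categories $\bfW/Y$ and $L/Y$ are cofiltered for every word $Y$.
Consequently $|\bfW|\simeq|\bfG|$, and the component of $X$ in $|\bfW|$ is a
classifying space for $\Gamma(X)$.
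\end{lemma}

\begin{proof}
For $\bfW/Y$ this follows directly from (F1) and (F2). An object $fs^{-1}$ of
$L/Y$ receives a morphism from the object $f$. By (F1), any two objects therefore
receive morphisms from a common one. Parallel morphisms in $L/Y$ have the same
image in $\bfG$, so they can be equalized. Cofiltered categories are
contractible, and Quillen's Theorem~A~\cite{Quillen} gives the rest.
\end{proof}

\begin{lemma}\label{lem:long}
An operad with one colour and an operation of arity $n\ge2$ is purely infinite.
For a purely infinite operad, every non-empty word has arbitrarily long
subdivisions.
\end{lemma}

\begin{proof}
In the first case, $\pi_0\oW$ is a quotient of the group
$\{1,2,\dots\}/(p\sim p+n-1)$. For the second statement, let $E$ represent the
neutral element of $\pi_0\oW$. Then $Y$ and $Y\oplus E^{\oplus m}$ are isomorphic
in $\bfG$. So they have a common subdivision, and its length exceeds $m$.
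\end{proof}

\subsection{Higman--Thompson groups with labels}\label{sec:labels}

Fix $n\ge2$, a group $A$, and an injective homomorphism
\[
\psi\colon A\longrightarrow A\wr\Br_n=A^n\rtimes\Br_n.
\]
These data define an operad with one colour, generated by the group $A$ of unary
operations and an $n$--ary operation $\kappa$, the \emph{caret}, subject to
$a\kappa=\kappa\psi(a)$. Its category $\bfW(\psi)$ is the usual category of
labelled braided forest diagrams; compare~\cite{Thumann,SkW1,SZ}. The objects are
the natural numbers. A morphism $p\to m$ is uniquely of the form $Fg$, with
$g\in A\wr\Br_p$ and $F$ a planar $n$--ary forest with $p$ leaves and $m$ roots.
To compose, one moves labelled braids past carets, replacing a strand with label
$a$ by $n$ parallel strands into which $\psi(a)$ is inserted. This category is
cancellative on both sides, since $\psi$ is injective, and it satisfies (F1)
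because two forests with the same roots have a common expansion. In particular,
$L$ is faithful.

\begin{example}\label{ex:groups}
If $A$ is trivial, then $\Gamma(r)$ is $\bV_{n,r}$ for $k=2$, and $\rmV_{n,r}$
for $k=\infty$. Now let $k=2$. For any group $A$, the diagonal
$\psi(a)=((a,\dots,a),1)$ gives the labelled group $\bV_{n,r}(A)$. For $A=\bbZ$,
the choices $\psi(1)=((1,\dots,1),\Delta)$ and $\psi(1)=((1,\dots,1),\Delta^2)$,
with $\Delta\in\Br_n$ the half twist, give $\RV_{n,r}$ and $\RV^+_{n,r}$.
\end{example}

\subsection{Group completion and delooping}\label{sec:deloop}

Let $\bfM$ be a small strict braided monoidal category. The topological monoid
$M=|\bfM|$ is naturally equivalent to an $\rmE_k$--space. It has a $k$--fold
delooping $\rmB^kM$, a pointed space for $k=2$ and a spectrum for $k=\infty$,
with $\Omega^k\rmB^kM\simeq\Omega\rmB M$. The functor $\rmB^k$ commutes with
geometric realizations. If $\bfM$ is freely generated by a groupoid $\mathbf Z$,
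then $\rmB^kM\simeq\Sigma^k|\mathbf Z|_+$. For these standard facts,
see~\cite{Segal,FSV} and~\cite[Sec.~5.2.6]{Lurie}. We also need the group
completion theorem with local coefficients.

\begin{theorem}[{\cite{McDS}, \cite[Thm.~1.1]{RW}}]\label{thm:gc}
Let $M$ be a homotopy commutative topological monoid, and let $x\in M$ be such
that every element of $\pi_0M$ divides a power of $[x]$. Then $M\to\Omega\rmB M$
extends to an acyclic map from the telescope of multiplication by $x$.
\end{theorem}

\section{Spaces associated to operad groups}\label{sec:spaces}

In this section, we show that the splittings of an object form a contractible
space. We phrase this as a property of a topological semigroup. It is the
analogue for spaces of Wodzicki's H-unitality~\cite{Wodzicki}.

\begin{definition}
For a topological semigroup $S$, let $\rmD_\bullet$ be the semi-simplicial space
with $\rmD_q=S^{q+2}$, whose $q+1$ face maps multiply neighbouring factors. We
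say that $S$ is \emph{H-unital} if multiplication induces a weak equivalence
$\|\rmD_\bullet\|\to S$.
\end{definition}

\begin{proposition}\label{prop:Hunital}
Suppose that an operad has a calculus of fractions and that every non-empty word
has arbitrarily long subdivisions. Then $S=|\oW|$ is H-unital.
\end{proposition}

The proof uses the semi-simplicial set $C(p)$ with $q$--simplices
\[
C(p)_q=\bigsqcup_{\substack{p_0+\dots+p_{q+1}=p\\ p_i\ge1}}
(\Br_{p_0}\times\dots\times\Br_{p_{q+1}})\backslash\Br_p,
\]
and with face maps that merge neighbouring blocks. For $k=\infty$ this is the
Coxeter complex of the symmetric group, a $(p-2)$--sphere. For $k=2$ it is
Deligne's building of the braid group, which is homotopy equivalent to a wedge of
$(p-2)$--spheres~\cite[\S2]{Deligne}. In both cases $C(p)$ is $(p-3)$--connected.

For $q\ge-1$, let $\mu_q\colon\oW^{q+2}\to\oW$ be concatenation. For a non-empty
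word $X$, the comma categories $X/\mu_q$ with $q\ge0$ form a semi-simplicial
category. We denote its realization by $\Phi(X)$. This is a contravariant functor
of $X$.

\begin{lemma}\label{lem:Phi}
There is a weak equivalence $\Phi(X)\simeq\|C(|X|)\|$.
\end{lemma}

\begin{proof}
An object of $X/\mu_q$ is a tuple $(Y_0,\dots,Y_{q+1})$ with a morphism
$f\colon X\to Y_0\oplus\dots\oplus Y_{q+1}$. Let $p_i$ be the total number of
inputs of those operations of $f$ that have their output in $Y_i$.
By~\eqref{eq:rel}, the braid of $f$ has a well-defined coset modulo
$\Br_{p_0}\times\dots\times\Br_{p_{q+1}}$. Composing $f$ with a sum of morphisms
$Y_i\to Y_i'$ does not change this coset. We obtain functors
$X/\mu_q\to C(|X|)_q$ to discrete sets, and they commute with the face maps.

Given a coset, choose a representative
$\beta\colon X\to X_0\oplus\dots\oplus X_{q+1}$, where $|X_i|=p_i$. Every $f$ over
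this coset has the form $(f_0\oplus\dots\oplus f_{q+1})\beta$ with
$f_i\colon X_i\to Y_i$. The $f_i$ are unique, because the
relations~\eqref{eq:rel} act separately on the blocks. So $\beta$ is an initial
object of the fibre, and the functors are weak equivalences.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Hunital}]
As in the proof of Quillen's Theorem~A, the projections
\[
\hocolim_{X\in\oW^{\op}}|X/\mu_q|\longrightarrow|\oW^{q+2}|
\]
are weak equivalences for all $q\ge-1$. They are compatible with the faces and
the augmentation. Since $X/\mu_{-1}$ is contractible, the map
$\|\rmD_\bullet\|\to S$ is equivalent to
\begin{equation}\label{eq:proj}
\hocolim_{\oW^{\op}}\Phi\longrightarrow\hocolim_{\oW^{\op}}*.
\end{equation}
Let $\bfW_m\subset\oW$ be the full subcategory of words of length at least $m$.
For every non-empty $Y$, the full subcategory $\bfW_m/Y$ of $\bfW/Y$ is non-empty
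and closed under further subdivision. It is therefore cofiltered, by
Lemma~\ref{lem:fractions}. By cofinality, we may replace $\oW$ by $\bfW_m$
in~\eqref{eq:proj}. On $\bfW_m$ the values of $\Phi$ are $(m-3)$--connected by
Lemma~\ref{lem:Phi}. Thus~\eqref{eq:proj} is $(m-2)$--connected for every $m$.
\end{proof}

\section{Homological stability}\label{sec:stability}

In this section, we deduce stability from H-unitality. Let $\bfM$ be a small
strict braided monoidal category that is the disjoint union of its unit object,
with only the identity morphism, and a full subcategory $\bfS$ closed under
$\oplus$. Put $S=|\bfS|$, let $\iota\colon S\to K=\Omega\rmB|\bfM|$ be the
canonical map, and write $\lambda_s,\rho_s\colon S\to S$ for left and right
multiplication by $s\in S$. The braiding gives homotopies
$\lambda_s\simeq\rho_s$.

\begin{proposition}\label{prop:stability}
Suppose that $S$ is H-unital and that $\pi_0S$ is a group. Then
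\[
(\lambda_x)_*\colon\rmH_*(S;\lambda_x^*\calL)\longrightarrow\rmH_*(S;\calL)
\]
is an isomorphism for every $x\in S$ and every local system $\calL$ pulled back
from $K$.
\end{proposition}

We first draw the consequences. The proof follows in Section~\ref{sec:proof}.

\subsection{Stability theorem}

\begin{theorem}\label{thm:criterion}
If $S$ is H-unital and $\pi_0S$ is a group, then $\iota\colon S\to K$ is acyclic.
\end{theorem}

\begin{proof}
Any $x\in S$ satisfies the hypothesis of Theorem~\ref{thm:gc}. Multiplication by
$x$ takes $|\bfM|$ into $S$, so the telescopes for $|\bfM|$ and for $S$ are
equivalent. Each stage of the latter maps to $K$ by a translate of $\iota$. By
Proposition~\ref{prop:stability}, the inclusion of the first stage is then a
homology isomorphism for all local systems on $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:operad}]
By Lemma~\ref{lem:long} and Proposition~\ref{prop:Hunital}, the preceding theorem
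applies to $\bfM=\bfW$. Restrict $\iota$ to the component $\rmB\Gamma(X)$ of $X$,
and translate to the base point component.
\end{proof}

In particular, the homomorphisms $\Gamma(X)\to\Gamma(X\oplus Y)$, such as
$\bV_{n,r}\to\bV_{n,r+1}$, are homology isomorphisms in all degrees and with all
abelian coefficients.

\subsection{Proof of Proposition~\ref{prop:stability}}\label{sec:proof}

Let $\pi=\pi_1(K,1)$. As $K$ is a double loop space, $\pi$ is abelian, and left
and right translations identify it in the same way with the fundamental group of
any component. Choose a universal cover of each component of $K$, and pull these
back along $\iota$ to a principal $\pi$--bundle $\wt S\to S$. Since $\iota$ is
multiplicative up to homotopy, the bundles $\lambda_s^*\wt S$ and $\rho_s^*\wt S$
are isomorphic to $\wt S$. So $\lambda_s$ and $\rho_s$ have $\pi$--equivariant
lifts, and we will only use such lifts. Over each component of $S$, two lifts of
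the same map differ by an element of $\pi$.

Fix a lift $\ell$ of $\lambda_x$, and let $N_j$ be the $j$th relative homology
group of the map $\ell$. There is a long exact sequence
\begin{equation}\label{eq:les}
\cdots\to\rmH_j(\wt S)\xrightarrow{\ell_*}\rmH_j(\wt S)\xrightarrow{\ i\ }N_j
\xrightarrow{\ \partial\ }\rmH_{j-1}(\wt S)\xrightarrow{\ell_*}
\rmH_{j-1}(\wt S)\to\cdots.
\end{equation}
The chains on $\wt S$ are free over $\bbZ[\pi]$, so it suffices to show that all
the groups $N_j$ vanish.

For $s\in S$, consider
\[
\wt S^s=\rho_s^*\wt S=\{(y,t)\in S\times\wt S\mid t\text{ lies over }ys\},
\qquad \ell^s(y,t)=(xy,\ell t).
\]
If we identify the source and the target of $\ell^s$ with $\wt S$, it becomes a
lift of $\lambda_x$. As $\lambda_x$ is bijective on $\pi_0$, we can adjust the
identification of the target on each component so that $\ell^s$ becomes $\ell$.
The projection $(y,t)\mapsto t$ then gives a map from the sequence~\eqref{eq:les}
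to itself, which is induced by lifts of $\rho_s$ on the groups $\rmH_*(\wt S)$.
We denote all the components of this map by $R_s$.

\begin{lemma}\label{lem:nil}
For all $s,s'\in S$, the composite $R_sR_{s'}$ is zero on $N_j$.
\end{lemma}

\begin{proof}
As $\pi_0S$ is a group, we have $[s]=[x][u]$ for some $u\in S$. Hence
$\rho_s\simeq\lambda_x\lambda_u\simeq\lambda_u\lambda_x$. Let $\ell'$ be a lift
of $\lambda_u$. Over each component of $S$, any lift of $\rho_s$ is homotopic to
both $\ell\ell'$ and $\ell'\ell$, up to the action of elements of $\pi$. The
kernel and the image of $\ell_*$ are direct sums, over $\pi_0S$, of
$\bbZ[\pi]$--submodules. It follows that, on $\rmH_*(\wt S)$, every $R_s$
annihilates the kernel of $\ell_*$ and takes values in the image of $\ell_*$.

Now let $c\in N_j$. Then $\partial R_{s'}c=R_{s'}\partial c=0$, so that
$R_{s'}c=i(b)$ for some $b$. Therefore $R_sR_{s'}c=i(R_sb)=0$.
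\end{proof}

\begin{lemma}\label{lem:gen}
If $N_j=0$ for all $j<d$, then $N_d=\sum_{s\in S}R_sN_d$.
\end{lemma}

\begin{proof}
Let $\wt\rmD_q=\rmD_q\times_S\wt S$. By H-unitality, the map
$\|\wt\rmD_\bullet\|\to\wt S$ is a weak equivalence. The maps
\[
\ell_q(y,s_1,\dots,s_{q+1};t)=(xy,s_1,\dots,s_{q+1};\ell t)
\]
form an endomorphism of $\wt\rmD_\bullet$ over $\ell$. The projection
$\wt\rmD_q\to S^{q+1}$ to the coordinates $s_1,\dots,s_{q+1}$ is a fibration. The
map $\ell_q$ preserves its fibres, and it acts on a fibre as $\ell^s$ for
$s=s_1\cdots s_{q+1}$. By the relative Serre spectral sequence, the relative
homology $\rmH_j(\ell_q)$ vanishes for $j<d$, and $\rmH_d(\ell_0)$ is generated by
the images of the groups $\rmH_d(\ell^s)\cong N_d$. The spectral sequence of the
skeletal filtration of $\|\wt\rmD_\bullet\|$ now shows that
$\rmH_d(\ell_0)\to N_d$ is surjective. On the fibre over $s$, this map is $R_s$.
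\end{proof}

We conclude by induction on $d\ge0$. If $N_j=0$ for $j<d$, the two lemmas give
$N_d=\sum_{s,s'}R_sR_{s'}N_d=0$. This proves
Proposition~\ref{prop:stability}.\qed

\section{The classifying space for the Higman--Thompson groupoids}
\label{sec:classifying}

We return to the category $\bfW=\bfW(\psi)$ of Section~\ref{sec:labels} and
compute its delooping. The free braided monoidal groupoid on $A$ is
$\bigsqcup_pA\wr\Br_p$. The composite
\[
\rmB A\xrightarrow{\rmB\psi}\rmB(A\wr\Br_n)\longrightarrow\Omega^k\Sigma^k\rmB A_+
\]
is adjoint to a self-map $\Psi$ of $\Sigma^k\rmB A_+$. Let $\rmT(\psi)$ be the
reduced mapping torus of $\Psi$, that is, the homotopy coequalizer of $\Psi$ and
the identity in pointed spaces (or in spectra, if $k=\infty$).

\begin{theorem}\label{thm:labelled}
There is an equivalence $\rmB^k|\bfW(\psi)|\simeq\rmT(\psi)$. Hence there is an
acyclic map $\rmB\Gamma(r)\to\Omega^k_0\rmT(\psi)$ for every $r\ge1$.
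\end{theorem}

We will resolve $|\bfW|$ by free $\rmE_k$--spaces. Call a morphism $Fg$
\emph{elementary} if each tree of $F$ has at most one caret. Let $\bfE_q$ be the
groupoid of chains $X_0\to\dots\to X_q$ in $\bfW$ with elementary composite, with
the isomorphisms of such diagrams in $\bfW$ as morphisms. Sums and factors of
elementary morphisms are elementary, so $\bfE_\bullet$ is a simplicial strict
braided monoidal groupoid.

\begin{lemma}\label{lem:stein}
The realization of $q\mapsto|\bfE_q|$ is equivalent to $|\bfW|$ as an
$\rmE_k$--space.
\end{lemma}

\begin{proof}
There are simplicial braided monoidal functors
$\bfE_\bullet\to\Fun([\bullet],\bfG)\leftarrow\bfG$, and the second is a levelwise
equivalence. By Lemma~\ref{lem:fractions}, it is enough to show that the first
realizes to a weak equivalence. Its target is constant up to homotopy, so the
homotopy fibre of its realization over an object $r$ can be computed levelwise.

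As $L$ is faithful, the category $L/r$ is equivalent to a poset $\calP$, which is
contractible by Lemma~\ref{lem:fractions}. The functor
$\bfE_q\to\Fun([q],\bfG)$ is faithful too. Its homotopy fibre is therefore a set,
namely the set of chains $a_0\le\dots\le a_q$ in $\calP$ for which $a_0\to a_q$
is elementary. It remains to show that the subcomplex $\calP_{\rm el}$ of
$|\calP|$ formed by these chains is contractible. This is Stein's
argument~\cite{Stein}; see~\cite{BFMWZ} for $\bV$.

Let $a<b$ be given by a non-elementary morphism $Fg$. The elements of the open
interval $(a,b)$ correspond to the proper subforests $F'\subset F$ that contain
all the roots and at least one caret. Let $F'_0$ consist of the carets of $F'$ at
the roots. Since $F_0\ne F$, the inclusions $F'\supset F'_0\subset F_0$ contract
$|(a,b)|$. We obtain $|\calP|$ from $\calP_{\rm el}$ by attaching the
contractible complexes $|[a,b]|$ of the non-elementary intervals, in increasing
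order of the number of carets. Each is attached along $|[a,b)|\cup|(a,b]|$. This
is the suspension of $|(a,b)|$, so it is contractible. Thus
$\calP_{\rm el}\simeq|\calP|\simeq*$.
\end{proof}

Let $e_0\in\bfE_q$ be the constant chain at $1$. For $1\le i\le q$, let $e_i$ be
the chain
\[
n=\dots=n\stackrel{\kappa}\longrightarrow1=\dots=1
\]
with $\kappa$ as its $i$th arrow. The group $A$ acts on each of these chains,
through $\psi$ on the terms $n$.

\begin{lemma}\label{lem:free}
The groupoid $\bfE_q$ is equivalent to the free braided monoidal groupoid on the
$q+1$ copies of $A$ given by $e_0,\dots,e_q$.
\end{lemma}

\begin{proof}
Absorbing the factors $g$ one at a time, starting from the last arrow, we see that
every chain is isomorphic to a chain of forests. A chain of forests with
elementary composite is a sum of the $e_i$, with one summand for each root. By
cancellation, an isomorphism between two such sums is determined by its last
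component $g\in A\wr\Br_m$. The permutation underlying $g$ has to match summands
of the same type. Conversely, every such $g$ extends to an isomorphism of chains,
by the braiding and the actions of $A$. So the functor from the free groupoid is
essentially surjective and fully faithful.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:labelled}]
By the two lemmas and Section~\ref{sec:deloop}, the delooping $\rmB^k|\bfW|$ is the
realization of a simplicial object whose $q$th term is a wedge of copies of
$\Sigma^k\rmB A_+$, indexed by $e_0,\dots,e_q$. The degeneracies are inclusions of
wedge summands, and they act on the indices as they do on the simplices of the
circle $\Delta^1/\partial\Delta^1$. The only non-degenerate summands are thus
$e_0$ for $q=0$ and $e_1$ for $q=1$. So the realization is the homotopy
coequalizer of the two face maps on the latter summand. These take the target and
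the source of $\kappa$, and hence they are the identity and $\Psi$. The second
statement follows from Lemma~\ref{lem:long} and Theorem~\ref{thm:operad}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $k=2$ and $A$ trivial. Then $\Psi\colon S^2\to S^2$ has degree $n$, and its
reduced mapping torus is $S^2\cup_{n-1}e^3$.
\end{proof}

For $k=\infty$ the same computation gives $\bbM_{n-1}$, and we
recover~\eqref{eq:SW}.

\section{Computational consequences}\label{sec:explicit}

In this section, we take $k=2$ and apply Theorem~\ref{thm:labelled} to the groups
of Example~\ref{ex:groups}. The space $\rmT(\psi)$ is simply connected, and there
is a long exact sequence
\begin{equation}\label{eq:wang}
\cdots\to\rmH_j(A)\xrightarrow{\Psi_*-1}\rmH_j(A)\to\wt\rmH_{j+2}(\rmT(\psi))
\to\rmH_{j-1}(A)\to\cdots.
\end{equation}

\begin{lemma}\label{lem:torus}
For $\bV_{n,r}(A)$ we have $\rmT(\psi)\simeq\rmP^3(n-1)\wedge\rmB A_+$. For
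$\RV_{n,r}$ and $\RV^+_{n,r}$, the reduced homology of $\rmT(\psi)$ is
$\bbZ/(n-1)$ in degrees $2$ and $3$, and zero otherwise.
\end{lemma}

\begin{proof}
For the diagonal $\psi$, the map $\Psi$ is the $n$--fold sum of the identity, that
is, the smash product of $\rmB A_+$ with a map $S^2\to S^2$ of degree $n$. This
gives the first statement. In the ribbon cases $A=\bbZ$, and $\Psi_*$ is
multiplication by $n$ on $\rmH_0(A)$. On $\rmH_1(A)$ it is $\psi_*$ followed by
the homology suspension
$\rmH_1(A\wr\Br_n)\to\rmH_3(\Sigma^2\rmB A_+)=\rmH_1(A)$. The latter map is the
identity on each of the $n$ copies of $A$. It vanishes on $\Br_n$, where it factors
through $\rmH_3(S^2)$. So $\Psi_*=n$ again, and~\eqref{eq:wang} applies.
\end{proof}

\begin{theorem}\label{thm:acyclic}
For all $r\ge1$ and all groups $A$, the groups $\bV_{2,r}$, $\bV_{2,r}(A)$,
$\RV_{2,r}$ and $\RV^+_{2,r}$ are acyclic.
\end{theorem}

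\begin{proof}
For $n=2$, the spaces in Lemma~\ref{lem:torus} are simply connected and acyclic,
hence contractible.
\end{proof}

\begin{theorem}\label{thm:finite}
Let $n\ge3$ and $r\ge1$. In positive degrees, the homology groups of $\bV_{n,r}$,
$\RV_{n,r}$ and $\RV^+_{n,r}$ are finite, of order dividing a power of $n-1$.
Moreover,
\[
\rmH_1(\bV_{n,r})\cong
\begin{cases}
\bbZ/(n-1)&n\text{ even,}\\
\bbZ/(2n-2)&n\text{ odd.}
\end{cases}
\]
\end{theorem}

\begin{proof}
The finite abelian groups of order dividing a power of $n-1$ form a Serre class.
By Lemma~\ref{lem:torus} it contains the reduced homology groups of $\rmT(\psi)$.
Hence it contains the homotopy groups of that space, and then also the reduced
homology groups of the connected H-space $\Omega^2_0\rmT(\psi)$. By
Theorem~\ref{thm:main}, we have $\rmH_1(\bV_{n,r})\cong\pi_3\rmP^3(n-1)$. By
Whitehead's exact sequence~\cite{Whitehead}, the group $\pi_3\rmP^3(m)$ is the
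value of the universal quadratic functor on $\bbZ/m$. This is $\bbZ/m$ for $m$ odd
and $\bbZ/2m$ for $m$ even.
\end{proof}

\section{Ample groupoids}\label{sec:ample}

In this section, we prove Theorems~\ref{thm:ample} and~\ref{thm:AH}. Let $\calG$
be an ample groupoid with non-empty compact Hausdorff unit space $X$.
Following~\cite{Li}, we consider the permutative groupoid $\bfB$ whose objects are
the compact open subsets of the spaces $X\times\{1,\dots,m\}$, for $m\ge0$. Its
morphisms are the compact open bisections of the product of $\calG$ with the pair
groupoid of $\bbN$, and its sum is disjoint union. Then
$\rmF(\calG)=\Aut_\bfB(X)$ and $\bbK(\calG)=\rmB^\infty|\bfB|$. An object is
\emph{full} if its projection to $X$ meets every orbit. It is \emph{properly
infinite} if it contains two disjoint isomorphic copies of itself.

\subsection{Proof of Theorem~\ref{thm:ample}}

Assume that every full compact open subset of $X$ is properly infinite. Then a
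full object $V$ contains a copy of every object. Indeed, $V$ contains a copy of
its projection $V_0\subset X$. By compactness, every object embeds in a finite sum
of copies of $V_0$, and that sum embeds in $V_0$.

Let $\bfS\subset\bfB$ be the full subgroupoid of full objects. For $U,V\in\bfS$,
embedding $U\oplus X$ in $V$ shows that $V\cong U\oplus V'$ with $V'$ full. So
$\pi_0\bfS$ is a group.

\begin{lemma}\label{lem:colour}
Let $U=P_1\sqcup\dots\sqcup P_m$ be a partition of an object into compact open
sets. There is a compact open set $Z\subset U$ such that $V\cap Z$ and
$V\setminus Z$ are full whenever $V$ is a full union of some of the $P_i$.
\end{lemma}

\begin{proof}
For each such $V$, choose embeddings $f_0,\dots,f_m\colon X\to V$, given by
bisections, with disjoint images. For $a\ne b$, join $f_a(x)$ and $f_b(x)$ by an
edge if they lie in the same $P_i$. This gives a graph on $U$, defined by finitely
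many homeomorphisms between compact open sets. Each edge stays inside one orbit and
one $P_i$. By the pigeonhole principle, each orbit has an edge inside each $V$.

The images of all the $f_a$ generate a finite partition $C_1,\dots,C_t$ of $U$,
and no edge has both ends in the same $C_j$. Recursively, let $Z_j$ be the set of
points of $C_j$ with no neighbour in $Z_1\cup\dots\cup Z_{j-1}$. Then
$Z=\bigcup_jZ_j$ is compact and open, and it is a maximal independent set. So every
point that has a neighbour has one on the other side of $Z$. The claim follows.
\end{proof}

\begin{lemma}
The semigroup $S=|\bfS|$ is H-unital.
\end{lemma}

\begin{proof}
The sum functor $\bfS^{q+2}\to\bfS$ is faithful. Its homotopy fibre over $U$ is the
set of ordered partitions of $U$ into $q+2$ full compact open sets. Let $\calQ$ be
the poset of compact open $W\subset U$ such that $W$ and $U\setminus W$ are full,
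where $W<W'$ means that $W\subset W'$ and that $W'\setminus W$ is full. The
partitions correspond to the chains $W_0<\dots<W_q$ in $\calQ$, so the homotopy
fibre of $\|\rmD_\bullet\|\to S$ over $U$ is $|\calQ|$.

Given a finite subposet of $\calQ$, possibly empty, apply Lemma~\ref{lem:colour}
to the partition of $U$ that it generates. Then $Z\in\calQ$, the map
$W\mapsto W\cap Z$ from the subposet to $\calQ$ preserves the order, and
$W>W\cap Z<Z$. So $\calQ$ is non-empty, and the inclusion of every finite subposet
is null-homotopic.
\end{proof}

Let $\bfM$ be $\bfS$ with the unit adjoined. By Theorem~\ref{thm:criterion}, the map
$S\to\Omega\rmB|\bfM|$ is acyclic. The functor $X\oplus-$ takes $\bfB$ into
$\bfS$, so its telescopes on $|\bfM|$ and on $|\bfB|$ are equivalent. By
Theorem~\ref{thm:gc}, the map $\Omega\rmB|\bfM|\to\Omega^\infty\bbK(\calG)$ is a
homology isomorphism of loop spaces, and hence an equivalence. Restricting to the
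component of $X$ proves Theorem~\ref{thm:ample}.\qed

\subsection{Rigid systems}

The groupoid of Theorem~\ref{thm:AH} will have an automorphism of $X\oplus X$ whose
index is not attained on $X$. We construct it as a limit of finite approximations.

\begin{definition}
A \emph{system} consists of a finite set $P$ of \emph{cells} with real weights
$\mu(p)>0$, a subset $U\subset P$, and a finite set of \emph{arrows}. An arrow
$\gamma\colon D_\gamma\to R_\gamma$ comes with disjoint non-empty subsets
$D_\gamma,R_\gamma\subset P$ of the same total weight, and with an integer
$\nu(\gamma)$. The \emph{monoid} of the system is the quotient of the commutative
monoid $\bbN^P\oplus\bbZ z$ by the relations
\[
D_\gamma=R_\gamma+\nu(\gamma)z,
\]
where a set of cells stands for the sum of its elements. The system is \emph{rigid}
if $U\ne U+jz$ in this monoid for all $j\ne0$.
\end{definition}

We give $z$ the weight $0$, so that the relations preserve weight. The
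\emph{initial system} has five cells $u,a_1,a_2,b_1,b_2$ of weight $1$, and
$U=\{u\}$. It has four arrows $\alpha_i\colon\{u\}\to\{a_i\}$ and
$\beta_i\colon\{u\}\to\{b_i\}$ with $\nu=0$, and one arrow
\[
\sigma\colon\{a_1,a_2\}\longrightarrow\{b_1,b_2\},\qquad\nu(\sigma)=1.
\]
It is rigid, because the relation of $\sigma$ cannot be applied to an element of
weight $1$.

We modify systems by three moves. When a cell is cut, it is replaced by its pieces
in $U$ and in all the sets $D_\gamma$ and $R_\gamma$.
\begin{itemize}
\item[(H)] \emph{Halving a cell $p$.} Cut $p$ into two cells $p',p''$ of weight
$\mu(p)/2$.
\item[(R)] \emph{Resolving an arrow
$\gamma\colon\{p_1,\dots,p_m\}\to\{q_1,\dots,q_l\}$.} Cut each $p_i$ into cells
$p_{i1},\dots,p_{il}$ and each $q_j$ into cells $q_{1j},\dots,q_{mj}$, with
$\mu(p_{ij})=\mu(q_{ij})=\mu(p_i)\mu(q_j)/\mu(D_\gamma)$. Replace $\gamma$ by
arrows $\gamma_{ij}\colon\{p_{ij}\}\to\{q_{ij}\}$, and choose any integers
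$\nu(\gamma_{ij})$ with sum $\nu(\gamma)$.
\item[(C)] \emph{Connecting $U$ to a cell $v\in U$.} Choose $m$ with
$m\mu(v)>\mu(U)$. Add cells $v_1,\dots,v_m$ of weight $\mu(v)$ and a cell $v_0$ of
weight $m\mu(v)-\mu(U)$, none of them in $U$. Add arrows $\{v\}\to\{v_i\}$ for
$1\le i\le m$ and an arrow $U\cup\{v_0\}\to\{v_1,\dots,v_m\}$, all with $\nu=0$.
\end{itemize}

\begin{proposition}\label{prop:rigid}
Each of the three moves preserves rigidity.
\end{proposition}

\begin{proof}
Let $M$ and $M'$ be the monoids before and after the move. For (H), the assignment
$p'\mapsto p$, $p''\mapsto0$ defines a homomorphism $M'\to M$ that preserves $U$
and $z$.

For (C), consider a chain of relations leading from $U$ to $U+jz$. All its terms have
weight $\mu(U)$. So it does not use the last new arrow, and $v_0$ never appears.
Substituting $v$ for $v_1,\dots,v_m$ gives $U=U+jz$ in $M$.

For (R), we use Wehrung's method of amalgamating along a unitary
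submonoid~\cite{Wehrung}. Let $\Lambda$ be the free commutative monoid on symbols
$e_{ij}$, viewed as $m\times l$ matrices. Let $Q\subset\Lambda$ be the submonoid
generated by the rows $r_i=\sum_je_{ij}$ and the columns $c_j=\sum_ie_{ij}$.
Suppose that a matrix in $\Lambda$ has entries $x_i+y_j$ with $x_i,y_j\in\bbZ$.
After a shift we have $\min_ix_i=0$. Then all $y_j\ge0$, and the matrix lies in
$Q$. Consequently,
\begin{equation}\label{eq:unitary}
f\in\Lambda,\quad c\in Q,\quad c+f\in Q\quad\Longrightarrow\quad f\in Q.
\end{equation}
The entries determine $(x_i),(y_j)$ up to a shift $(x_i+t),(y_j-t)$. So $Q$ is
presented by the single relation $\sum_ir_i=\sum_jc_j$. By the relation of $\gamma$,
there is thus a homomorphism $\varphi\colon Q\to M$ with
\[
\varphi(r_i)=p_i,\qquad\varphi(c_j)=q_j+\sum_i\nu(\gamma_{ij})z.
\]
The pushout $M^\sharp$ of $M\leftarrow Q\to\Lambda$ is the quotient of
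$M\times\Lambda$ by the equivalence relation generated by
$(y+\varphi(c),f)\sim(y,c+f)$. By~\eqref{eq:unitary}, the subset $M\times Q$ is a
union of equivalence classes, and $(y,f)\mapsto y+\varphi(f)$ is constant on each of
them. Hence $M\to M^\sharp$ is injective.

Now send $p_{ij}$ to $e_{ij}$ and $q_{ij}$ to $e_{ij}-\nu(\gamma_{ij})z$, and send
$z$ and the other cells to themselves. This respects the relations of the
$\gamma_{ij}$. It takes $\sum_jp_{ij}$ to $p_i$ and $\sum_iq_{ij}$ to $q_j$, so it
respects the other relations as well. We obtain a homomorphism $M'\to M^\sharp$ that
preserves $U$ and $z$. An equation $U=U+jz$ in $M'$ therefore holds in $M^\sharp$,
and then in $M$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:AH}}

Start with the initial system, and repeat the following \emph{round} infinitely
often. First halve all cells, one at a time. Then resolve, one at a time, all the
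arrows that are present at that point. Finally connect $U$ to each of its cells. All
the systems in this sequence are rigid by Proposition~\ref{prop:rigid}.

\smallskip\noindent\emph{The groupoid.}
The successive pieces of a cell form an inverse system of finite sets, whose limit is
a Cantor set. Let $Y$ be the disjoint union of these limits, taken over the initial
cells and the cells added by (C). We regard the cells of all the systems as compact
open subsets of $Y$; they form a basis. Let $X\subset Y$ be the Cantor set given by
$u$. In every system, it is the union of the cells in $U$.

Call an arrow \emph{original} if it is initial or added by (C). Its
\emph{descendants} are the arrows obtained from it by repeated resolution. In each
system, the sets $D_\delta$ of the descendants $\delta$ of $\gamma$ partition
$D_\gamma$, and the sets $R_\delta$ partition $R_\gamma$. After one more round, both
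partitions refine the cells of that system. So $\gamma$ defines a homeomorphism
$D_\gamma\to R_\gamma$ that takes $D_\delta$ onto $R_\delta$ for all descendants.
There is also a finitely additive integer-valued function $\nu_\gamma$ on the compact
open subsets of $D_\gamma$ with $\nu_\gamma(D_\delta)=\nu(\delta)$.

The free group on the original arrows now acts partially on $Y$. Its groupoid
$\calG_Y$ consists of the pairs $(w,y)$, where $w$ is a reduced word and $y$ lies in
the domain of the corresponding composite. It is Hausdorff, second countable and
ample. We let $\calG$ be its restriction to $X$.

\smallskip\noindent\emph{It is minimal.}
Once $U$ has been connected to $v$, every point of $X$ can be moved into some $v_i$,
and from there into $v$. These cells $v$ form a basis of $X$.

\smallskip\noindent\emph{It is essentially principal.}
A \emph{path} in a system consists of cells $c_0,\dots,c_t$ and a reduced word with
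letters $\delta_1,\dots,\delta_t$ in the arrows of that system and their inverses,
such that $c_{i-1}\in D_{\delta_i}$ and $c_i\in R_{\delta_i}$. (Inversion exchanges
$D$ and $R$.) Every path can be refined to a path in the next system. For (C), nothing
changes. For (H), we choose a half independently at each occurrence of the cell. When
$\gamma$ is resolved, a step $\gamma$ from $p_i$ to $q_j$ is replaced by $\gamma_{ij}$
from $p_{ij}$ to $q_{ij}$, and similarly for $\gamma^{-1}$. At all remaining positions
we choose arbitrary pieces. There is no conflict, because two consecutive letters
cannot both be $\gamma^{\pm1}$: the word is reduced, and $D_\gamma$ is disjoint from
$R_\gamma$. In the limit we obtain points $y_i\in c_i$ with $y_i=\delta_i(y_{i-1})$.

Suppose that a reduced word $w\ne1$ fixes a non-empty open set pointwise. Choose a cell
$c$ in this set at the start of a round, late enough that all letters of $w$ have been
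introduced. Following a point of $c$ along $w$ gives a path with $c_0=c_t=c$ and
$t\ge1$. When $c$ is halved, choose different halves at the two ends. Refining further,
we find $y_0\in c$ with $wy_0=y_t\ne y_0$, a contradiction. So the interior of the
isotropy of $\calG$ consists of units.

\smallskip\noindent\emph{A homomorphism on $\rmH_1(\calG)$.}
Recall from~\cite{Matui12} that $\rmH_1(\calG)$ is the kernel of
$s_*-r_*\colon C_c(\calG,\bbZ)\to C(X,\bbZ)$, modulo the elements
$1_B-1_{BB'}+1_{B'}$ for compact open bisections with $s(B)=r(B')$. The index map
sends $B\in\rmF(\calG)$ to $[1_B]$.

For an original arrow $\gamma$ and a compact open set $V\subset D_\gamma$, put
\[
\nu(\{\gamma\}\times V)=\nu_\gamma(V)=-\nu(\{\gamma^{-1}\}\times\gamma V).
\]
Define $\nu$ on a bisection $\{w\}\times V$ by summing over the letters of $w$. This
is additive in $V$, so it extends to a homomorphism $C_c(\calG_Y,\bbZ)\to\bbZ$.
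Cancelling letters contribute zero, and hence $\nu(BB')=\nu(B)+\nu(B')$ whenever
$s(B)=r(B')$. We obtain a homomorphism $\nu\colon\rmH_1(\calG)\to\bbZ$.

For $i,j\in\{1,2\}$, let $B_{ij}\subset\calG$ be the bisection given by the word
$\beta_j^{-1}\sigma\alpha_i$ on its whole domain. The sources of $B_{i1}$ and $B_{i2}$
partition $X$, and so do the ranges of $B_{1j}$ and $B_{2j}$. Thus
$\sum_{i,j}1_{B_{ij}}$ is a cycle. On this cycle $\nu$ takes the value
\[
\nu(\alpha_1)+\nu(\alpha_2)+\nu(\sigma)-\nu(\beta_1)-\nu(\beta_2)=1.
\]

\smallskip\noindent\emph{It vanishes on the full group.}
Let $M_\infty$ be the colimit of the monoids of our systems, along the maps that take a
cell to the sum of its pieces. Every compact open set $V\subset Y$ has a class
$[V]\in M_\infty$, which is additive on disjoint unions. If $V\subset D_\gamma$, then
$V$ is a finite disjoint union of sets $D_\delta$ for descendants $\delta$ of $\gamma$.
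Therefore $[V]=[\gamma V]+\nu_\gamma(V)z$. It follows that
\[
[s(B)]=[r(B)]+\nu(B)z
\]
for every compact open bisection $B$. For $B\in\rmF(\calG)$ this reads $U=U+\nu(B)z$.
This equation holds already in the monoid of one of the systems, and rigidity gives
$\nu(B)=0$. So $\nu$ is a surjection from the cokernel of the index map onto $\bbZ$.

Finally, by Theorem~\ref{thm:gc}, the group $\rmH_1(\Omega^\infty_0\bbK(\calG))$ is
the colimit of the groups $\rmH_1(\Aut_\bfB(X^{\oplus m}))$. An automorphism of
$X^{\oplus m}$ is a matrix of bisections of $\calG$, and summing $\nu$ over the entries
defines a homomorphism from this colimit to $\bbZ$. It vanishes on $\rmF(\calG)$, and
it takes the value $1$ on the automorphism $(B_{ij})$ of $X\oplus X$. This completes
the proof.\qed

\end{document}
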